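\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{No bi-infinite polymers for the KPZ equation in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KPZ equation on $\R^2$ with a Gaussian noise that is white in time and of finite range in space. At every noise strength, the associated directed polymer almost surely has no bi-infinite Gibbs measure, in any direction. The main estimate is a polynomial bound on the midpoint density that is uniform over the endpoints.
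\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $\xi$ be a spacetime white noise on $\R\times\R^d$. Fix a smooth, even, nonzero function $\phi\ge0$ supported in the ball of radius $1/2$; it need not be small. Convolving in space, put $\eta=\phi*\xi$ and $R=\phi*\phi$. Our object is the It\^o equation
\begin{equation}\label{e.she}
\partial_tU=\tfrac12\Delta U+U\eta,\qquad x\in\R^d,
\end{equation}
for which $\log U$ solves the KPZ equation. Let $Z_{s,t}(x,y)$ be its propagator from $(s,x)$ to $(t,y)$. The polymer joining these two points has, at time $u\in(s,t)$, the density
\begin{equation}\label{e.gibbs}
z\mapsto \frac{Z_{s,u}(x,z)Z_{u,t}(z,y)}{Z_{s,t}(x,y)}.
\end{equation}

Given the noise, a \emph{bi-infinite polymer} is a probability measure on sequences $(X_t)_{t\in\mathbb Z}$ in $\R^d$ under which, for all integers $s<u<t$, the law of $X_u$ given $X_s=x$ and $X_t=y$ has density \eqref{e.gibbs}. Every Gibbs measure on two-sided paths gives one. No condition is placed on its direction, its growth, or its dependence on the noise.

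\begin{theorem}\label{t.main}
Let $d=2$. Almost surely, there is no bi-infinite polymer. In particular, almost surely,
\[
\int_{\R^2}U(0,x)V(0,x)\,dx=\infty
\]
for all positive functions $U,V$ on $\R\times\R^2$ that satisfy, for all $s<t$,
\[
U(t,y)=\int U(s,x)Z_{s,t}(x,y)\,dx,\qquad V(s,x)=\int Z_{s,t}(x,y)V(t,y)\,dy .
\]
\end{theorem}

The theorem follows from a finite-volume estimate. Write $\rho_T(z\mid x,y)$ for \eqref{e.gibbs} with $(s,u,t)=(-T,0,T)$.

\begin{theorem}\label{t.mid}
Let $d=2$. There is a $c>0$ such that, for all large $T$,
\[
\PP\Big[\sup_{|x|,|y|\le T^{1+c}}\rho_T(0\mid x,y)>T^{-c}\Big]\le T^{-c}.
\]
\end{theorem}

The supremum is inside the probability, so the endpoints may be chosen after looking at the noise. In higher dimensions our result is conditional.

\begin{theorem}\label{t.high}
Theorems~\ref{t.main} and~\ref{t.mid} hold in any dimension in which $\Var\log Z_{0,t}(0,0)\ge t^a$ for some $a>0$ and all large $t$.
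\end{theorem}

The constants $c,C>0$ may depend on $d$ and $\phi$ and change from line to line.

\subsection{Context}
Dunlap, Gu and Komorowski \cite{DGK} analyzed the KPZ equation on a torus through the normalized product of a forward and a backward stationary solution. This product is a marginal of the bi-infinite polymer on the torus, and its conditional expectation given the past determines the diffusion constant of the height. They estimated that constant for the one-dimensional white noise, where the invariant measure is explicit, and asked about higher dimensions \cite[Section 5.3]{DGK}. Theorem~\ref{t.main} shows that the normalized product has no counterpart on $\R^2$, however the two solutions are chosen.

At zero temperature, the existence of such two-sided objects is the bigeodesic problem attributed to Furstenberg; see \cite{ADH}. In planar models, Licea and Newman \cite{LN} treated fixed directions. All directions at once were handled for exponential last passage percolation in \cite{BHS,BBS}, for the inverse-gamma polymer in \cite{BS}, and recently for planar first passage percolation in \cite{OAI}. These results concern paths in a two-dimensional spacetime, where they can be ordered.

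Beyond the planar case, the closest work is that of Alexander \cite{Ale}. He ruled out bigeodesics in first passage percolation in general dimension under unproved hypotheses: curvature of the limit shape, power-like growth of the standard deviation, and exponential concentration on that scale. For \eqref{e.she} and related equations, one-sided polymers and global solutions are studied in \cite{BK,BL,Li}. To our knowledge, Theorem~\ref{t.main} is the first unconditional result covering all directions for a strongly disordered polymer in more than one space dimension.

\subsection{Ingredients of the proof}
The plan follows a heuristic of Newman \cite{ADH}, implemented in \cite{BHS,Ale}. Let $r$ be the transversal scale at time $t$, and group the endpoints into boxes of side $r$. Per unit volume there are about $(t/r^2)^d$ relevant pairs of boxes. It thus suffices to show that $r$ exceeds $\sqrt t$ by a power of $t$, and that all polymers between two given boxes share few midpoints.

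For the first point we define a fluctuation scale $\Gamma(t)$ through fractional moments. The tools are the coarse-graining of \cite{CV}, a comparison of the mean with the growth rate in the spirit of \cite{AZ}, and a Gaussian convexity theorem \cite{Chen}. We need $\Gamma$ to grow polynomially when $d=2$. Having found no published proof, we include one. It starts from the variance bound of Newman and Piza \cite{NP}, in the Clark--Ocone form used in \cite{DGK}. That bound is borderline in $d=2$, and we gain a power by showing that the past carries at least $c\log t$ units of information about the present position.

For the second point we replace planar ordering by Ramsey's theorem. Two polymers with well separated midpoint laws must avoid each other either before or after time $0$. Many midpoints therefore produce many disjoint polymers on one side, and we can arrange that they follow one thin tube. As in \cite{BHS,Ale}, this is too costly. Kahane's inequality plays the part of the van den Berg--Kesten inequality at positive temperature.

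\subsection{Organization of the paper}
Section~\ref{s.mom} introduces $\Gamma$, and Section~\ref{s.growth} bounds it from below when $d=2$. Section~\ref{s.box} counts the midpoints of polymers between two boxes. The theorems are proved in Section~\ref{s.proof}, and Section~\ref{s.disc} describes what remains open. Two auxiliary estimates are left to the appendices.

\section{Fractional moments and the fluctuation scale}\label{s.mom}

\subsection{Preliminaries}
Let $p_t$ be the heat kernel, $P_tf=p_t*f$, and $\F_t$ the $\sigma$-algebra of the noise before time $t$. The Feynman--Kac formula reads $Z_{s,t}(x,y)=p_{t-s}(y-x)\bar Z_{s,t}(x,y)$, where $\bar Z_{s,t}(x,y)$ is the Brownian bridge average of $e^{H(B)}$ and
\[
H(B)=\int_s^t\eta(u,B_u)\,du-\tfrac12R(0)(t-s).
\]
We use the standard version of $Z$, which is positive, continuous, smooth in $(x,y)$, and satisfies the Chapman--Kolmogorov identity. We abbreviate $Z_t=Z_{0,t}$.

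We need two facts about Gaussian measures.

\emph{Convexity} \cite[Theorem 1]{Chen}. If $G$ is a convex $\sigma$-Lipschitz function of a standard Gaussian vector, then $\lambda\mapsto\lambda^{-1}\log\E e^{\lambda G}$, extended by $\E G$ at $0$, is convex on $\R$. By the logarithmic Sobolev inequality, its slope lies in $[0,\sigma^2/2]$, and $\|G-\E G\|_p\le C\sigma\sqrt p$. By finite-dimensional approximation, all this applies to the logarithm of a partition function of duration $t$, with $\sigma^2=R(0)t$.

\emph{Kahane's inequality} \cite{Kah}. Let $G,G'$ be centered Gaussian fields with bounded covariances on a finite measure space, and suppose that the covariance of $G$ is pointwise at least that of $G'$. Then for $0<n\le1$,
\[
\E\Big(\int e^{G-\frac12\Var G}\Big)^n\le \E\Big(\int e^{G'-\frac12\Var G'}\Big)^n .
\]

The law of the noise is invariant under translations, spatial reflection, time reversal, and the shears $x\mapsto x+Y(s)$ with $Y$ deterministic. Hence $\bar Z_t$ is a stationary field on $\R^{2d}$. Set
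\[
F_t(n)=\frac1n\log\E\bar Z_t(0,0)^n,\qquad m(t)=F_t(0)=\E\log\bar Z_t(0,0).
\]
By Jensen's inequality, for any probability measure $\varpi$ on $\R^{2d}$ and $0<n\le1$,
\begin{equation}\label{e.J}
\E\log\int\bar Z_t\,d\varpi\ge m(t),\qquad \frac1n\log\E\Big(\int\bar Z_t\,d\varpi\Big)^n\ge F_t(n).
\end{equation}
The law of $\bar Z_t(\cdot,y)$ does not depend on $y$. So for a deterministic measure $f$,
\begin{equation}\label{e.semi}
y\mapsto\E\log\int f(dx)Z_t(x,y)+\frac{|y|^2}{2t}\quad\text{is convex.}
\end{equation}

Jensen's inequality also shows that $m(t)$ and $\log\E(\int Z_t(0,y)dy)^n$ are superadditive. For $0<n\le1$, put
\[
\gamma(n)=\lim_{t\to\infty}\frac1{nt}\log\E\Big(\int Z_t(0,y)\,dy\Big)^n,
\]
and define $\gamma=\gamma(0)$ likewise with the expected logarithm. Then $F_t(n)\le t\gamma(n)$. The function $\psi(n)=\gamma(n)-\gamma$ is convex, nondecreasing and Lipschitz on $[0,1]$, with $\psi(0)=0$ and $\psi(1)=-\gamma$. Define
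\begin{gather*}
D(t)=\sup_{s\le t}\,(\gamma s-m(s)),\qquad \Theta(t)=\min_{0<n\le1}\Big(t\psi(n)+\frac1n\Big),\\
\Gamma(t)=D(t)+\Theta(t)+\log t\quad(t\ge2),\qquad \tau(n)=\frac1{n\psi(n)}\in(0,\infty].
\end{gather*}
We have $D(Kt)\le\lceil K\rceil D(t)$ and $\tau(n)\ge cn^{-2}$. Also $\Theta(t)\le2/n$ for $t\le\tau(n)$, and $\Theta(\tau(n))\ge1/n$ if $\tau(n)<\infty$.

For $n=1/\Gamma(t)$ we have $F_t(n)\le\gamma t+\Gamma(t)$. By convexity, $F_t(-n)\ge2m(t)-F_t(n)\ge\gamma t-3\Gamma(t)$. Therefore
\begin{equation}\label{e.tail}
\E\exp\big(|\log\bar Z_t(0,0)-\gamma t|/\Gamma(t)\big)\le C,\qquad \Var\log Z_t(0,0)\le C\Gamma(t)^2 .
\end{equation}

\subsection{Coarse-graining}

\begin{lemma}\label{l.cell}
Let $0<n\le1$ and $2\le S\le t$, and tile $\R^d$ by cubes $Q$ of side $r$. For every finite measure $\varpi$ on $\R^{2d}$,
\[
\E\Big(\int\bar Z_t\,d\varpi\Big)^n\le e^{n\mathcal M}\sum_{Q,Q'}\varpi(Q\times Q')^n,
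\]
where $\mathcal M=F_{t+2S-2}(n)-2m(S)+C(r^2/S+\log t)$.
\end{lemma}

\begin{proof}
By the subadditivity of $z^n$ and stationarity, we may assume that $\varpi$ is a probability measure on the product of two cubes centered at the origin. There $\bar Z_t\le t^Ce^{Cr^2/t}Z_t$. By concavity, removing the noise from the first and last unit time intervals increases the $n$th moment. For $x$ in the cube, $p_1(u-x)\le t^Ce^{Cr^2/S}p_S(u)$. The moment is thus at most $(t^Ce^{Cr^2/S})^n\,\E Y^n$, where
\[
Y=\iint p_S(u)Z_{t-2}(u,v)p_S(v)\,du\,dv .
\]
Now put noise into the two intervals of length $S$. Conditioning on the middle interval and using \eqref{e.J} gives $\E Z_{t+2S-2}(0,0)^n\ge e^{2nm(S)}\E Y^n$.
\end{proof}

\begin{corollary}\label{c.cg}
Let $0<n\le1$ and $2\le S\le t$. Put
\[
\mathcal E=D(S)+S\psi(n)+n^{-1}\log(2t/S)+\log t .
\]
\begin{enumerate}
\item[(i)] For every measure $f$,
\[
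\tfrac1n\log\E\big(\textstyle\int f(dx)Z_t(x,y)\big)^n\le\log P_{2t}f(y)+t\gamma(n)+C\mathcal E.
\]
\item[(ii)] For every probability measure $\nu$ on a ball of radius $O(\sqrt{t/n})$,
\[
\tfrac1n\log\E\big(\textstyle\iint\nu(dx)Z_t(x,y)dy\big)^n\le t\gamma(n)+C\mathcal E.
\]
\item[(iii)] If $t\ge3S$, then $F_t(n)\ge t\gamma(n)-C\mathcal E$.
\item[(iv)] $D(t)\le4D(S)+t\psi(n)+Cn^{-1}\log(2t/S)+C\log t$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $r^2=S/n$, so that $\mathcal M\le t\gamma(n)+C\mathcal E$. We have
\[
\sum_Q\sup_{x\in Q}e^{-n|x-y|^2/4t}\le C(t/S)^{d/2}\quad\text{and}\quad p_t(x)\le Ce^{-|x|^2/4t}p_{2t}(x).
\]
Lemma~\ref{l.cell} then gives (i) and (ii).

Next, decompose a point-to-line partition function of duration $kt$ according to the cubes visited at times $t,2t,\dots,kt$. Use the subadditivity of $z^n$, and apply Lemma~\ref{l.cell} conditionally at each step. Letting $k\to\infty$, we get $t\gamma(n)\le\mathcal M+Cn^{-1}\log(2t/S)$. After renaming the time, this says that for $t\ge3S$,
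\[
F_t(n)\ge\gamma t+(t-2S)\psi(n)-2D(S)-Cn^{-1}\log(2t/S)-C\log t .
\]
This contains (iii). Apply it with $n/2$, and use $m(t)\ge2F_t(n/2)-F_t(n)$ and $F_t(n)\le t\gamma(n)$. This bounds $\gamma t-m(t)$ as in (iv). For times up to $3S$, use $D(3S)\le3D(S)$.
\end{proof}

Let $n_*$ be the minimizer in $\Theta(t)$. Applying (iv) with $n=n_*/\sqrt K$, and then with $S=2$ and $n=n_*$, we obtain for $K\ge1$
\begin{equation}\label{e.grow}
\Gamma(Kt)\le C\Gamma(t)+CK^{2/3}\Theta(t),\qquad \Gamma(t)\le C\Theta(t)\log t .
\end{equation}
In particular $\Gamma(t)\le Ct^{2/3}$.

For the rest of this section assume $\gamma<0$. By the continuity of $\psi$, we can fix $n_0\in(0,1)$ with $2\le\tau(n_0)<\infty$. Put $n_k=8^{-k}n_0$, and let $\tau(n_0)=t_0\le t_1\le\cdots$ be finite with $t_k\le\tau(n_k)$. By (iv),
\[
n_kD(t_k)\le\tfrac12n_{k-1}D(t_{k-1})+C\big(1+\log(t_k/t_{k-1})+n_k\log t_k\big).
\]
Summing over $k$ gives
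\begin{equation}\label{e.sum}
\sum_{k=0}^Kn_k\Gamma(t_k)\le C(K+\log t_K).
\end{equation}

\subsection{High peaks}
With $Z_0(x,y)=\delta(x-y)$, define
\[
\mathcal I(t',t)=\E\log\Big(t^{-d/2}\iint e^{-(|x|^2+|y|^2)/t}Z_{t'}(x,y)\,dx\,dy\Big).
\]
The next lemma measures the gain from choosing the best of many places at which to cross a thin time slab.

\begin{lemma}\label{l.peak}
Let $n\le n_0$, $\tau=\tau(n)<\infty$ and $t=e^L\tau$ with $L\ge0$. There is a $t'\in[0,t]$ such that
\[
\mathcal I(t',t)\ge\gamma t'+cL/n-C\Gamma(\tau),\qquad D(t')\le C\Gamma(\tau)+CL^{2/3}/n .
\]
\end{lemma}

\begin{proof}
If $L\le C_0n\Gamma(\tau)$, take $t'=0$. Otherwise $L\ge C_0$, with $C_0$ a large constant, and we take $t'=dL\tau$. By \eqref{e.grow}, $\Gamma(t')\le C\Gamma(\tau)+CL^{2/3}/n$. Let $\mathcal E_0=C(\Gamma(\tau)+n^{-1}\log L)$. This bounds the errors in Corollary~\ref{c.cg} for $S=\tau$ and durations in $[t',2t']$.

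Let $\mathsf Z$ be the partition function of duration $2t'$ started uniformly in a unit cube, with a free end. Write $\mathsf Z(A)$ for its restriction to a set $A$ of paths. By Girsanov's theorem and shear invariance, inserting a factor $\exp(v\cdot(B_{s'}-B_s))$ multiplies $\mathsf Z$ in law by $\exp(|v|^2(s'-s)/2)$. Hence, for a unit vector $e$,
\[
\E\,\mathsf Z\big(e\cdot(B_{s'}-B_s)\ge b\big)^n\le e^{-nb^2/2(s'-s)}\,\E\mathsf Z^n .
\]
Sum this over the coordinate directions and the dyadic subintervals of $[0,t']$, with $b=C2^{-k/4}\sqrt{t'/n}$ at level $k$. We find that, for $w=C\sqrt{t'/n}$, the restriction $\hat Y$ of $\mathsf Z$ to paths with $\sup_{s\le t'}|B_s-B_0|\le w$ satisfies
\[
\E\hat Y^n\ge\tfrac12\E\mathsf Z^n\ge\tfrac12e^{n(2t'\gamma(n)-\mathcal E_0)} .
\]
The second inequality uses \eqref{e.J} and Corollary~\ref{c.cg}(iii).

Let $Y_s$ be the partition function up to time $s$ of the paths that have stayed in this tube. It is continuous in $s$. For $b\ge0$, let $\sigma$ be the first time at which $Y_s=e^{\gamma s+b}$. Conditioning at time $\sigma\wedge t'$ and using Corollary~\ref{c.cg}(ii),
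\[
\E\hat Y^n\le e^{n(b+2t'\gamma(n)+\mathcal E_0)}\big(\PP[\sigma\le t']+e^{-t'/\tau}\big).
\]
We can place $M=\lfloor c(t/t')^{d/2}\rfloor$ translates of the tube within distance $\sqrt{t/n}$ of the origin, so that they see independent noises. Choose $b=n^{-1}\log M-2\mathcal E_0$, which is positive. The last two displays give $\PP[\sigma\le t']\ge\frac1{2M}-e^{-dL}\ge\frac1{4M}$. So with probability at least $1/5$, some tube reaches its level by time $t'$.

On that event, keep only the first such tube, and let the paths move freely after it reaches the level. By \eqref{e.J}, the conditional mean of the logarithm defining $\mathcal I$ is at least
\[
\gamma t'+b-\tfrac d2\log t-C/n-D(t').
\]
On the complementary event, bound that logarithm below by $\int\log\bar Z_{t'}\,d\varpi-C$ for a deterministic probability measure $\varpi$, and use \eqref{e.tail}. Finally,
\[
b-\tfrac d2\log t\ge\tfrac d2(1-n_0)L/n-C\mathcal E_0 .
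\]
The lemma follows, since all the errors are $O(\Gamma(\tau)+L^{2/3}/n)$.
\end{proof}

\section{Polynomial growth in dimension two}\label{s.growth}

The later sections use only the following property:
\begin{equation}\label{e.G}
\Gamma(t)\ge t^a\qquad\text{for some $a>0$ and all large $t$.}
\end{equation}

\begin{proposition}\label{p.growth}
If $d=2$, then \eqref{e.G} holds.
\end{proposition}

Appendix~\ref{a.vsd} shows that $\gamma<0$ when $d=2$, so all of Section~\ref{s.mom} applies. Fix a large $T$, and let $s,s'$ be independent and uniform on $[T,2T]$. Put
\[
h(x)=\log Z_{-s,0}(0,x),\quad g(x)=\log Z_{0,s'}(x,0),\quad \mu=\frac{e^{h+g}}{\int e^{h+g}},\quad \bar\mu=\E[\mu\mid\F_0].
\]
Let $X$ be sampled from $\mu$. The symbol $\E$ averages over the noise only, and $\EE$ also averages over $s$, $s'$ and $X$.

Lengthening the polymer by $u\in[0,T]$ has a small average effect. Indeed, $\gamma t-m(t)$ lies in $[0,D(t)]$, and averaging over $s$ telescopes, so
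\begin{equation}\label{e.ins}
\EE\big[\log Z_{s+s'+u}(0,0)-\log Z_{s+s'}(0,0)\big]\le\gamma u+\tfrac uTD(4T)\le\gamma u+5D(u).
\end{equation}

\subsection{Reduction to an entropy estimate}

\begin{lemma}\label{l.NP}
Let $G(x)$ be an $\F_0$-measurable field, possibly depending on $s$, with $\E e^{G(x)}=1$ for every $x$. Then $\Gamma(T)^3\ge c\exp(\EE G(X))$.
\end{lemma}

\begin{proof}
The Malliavin derivative of $\log Z_{-s,s'}(0,0)$ at time $0$ is $\phi*\mu$. The Clark--Ocone formula and \eqref{e.tail} therefore give
\[
T^2\,\EE\int\bar\mu\,(R*\bar\mu)\le\int_{2T}^{4T}\Var\log Z_t(0,0)\,dt\le CT\Gamma(T)^2 .
\]
By Jensen's inequality and the joint convexity of relative entropy,
\begin{equation}\label{e.ent}
\log\EE\int\bar\mu\,(R*\bar\mu)\ge\EE\int\bar\mu\log\bar\mu-\EE\int\mu\log\frac{\mu}{R*\mu}.
\end{equation}

We claim that the last expectation is at most $C$. Let $\mu_0$ be the density obtained in place of $\mu$ when the noise in $[-1,1]$ is removed. Then $\nabla^2\log\mu_0\ge-2$. We can write $\mu=\mu_0e^V/\int\mu_0e^V$, where, given $\mu_0$, all exponential moments of $V(x)$ are bounded uniformly in $x$. Put $\hat R=R/\int R$ and $V'=V-\hat R*V$. Since $R$ is even,
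\[
\log(\hat R*\mu)\ge\hat R*\log\mu\ge\log\mu-V'-C .
\]
Moreover, $\int\mu V'\le\log\int\mu_0e^{V+V'}-\int\mu_0V$, which has bounded mean. This proves the claim.

Next, apply Corollary~\ref{c.cg}(i) to $[-s,0]$ and then to $[0,s']$, each time with $S=t$ and the optimal $n$. This gives
\[
\E\log\int e^{h+g+|x|^2/32T}\,dx\le\gamma(s+s')+C\Gamma(T).
\]
Subtracting $\E\log\int e^{h+g}$ and using Jensen's inequality, we get $\EE|X|^2\le CT\Gamma(T)$. Let $q=p_{T\Gamma(T)}$. Since $\EE\int qe^G=1$ and $d=2$,
\[
\EE\int\bar\mu\log\bar\mu\ge\EE\big[G(X)+\log q(X)\big]\ge\EE G(X)-\log(T\Gamma(T))-C .
\]
Inserting this in \eqref{e.ent} completes the proof.
\end{proof}

\subsection{The gain at each scale}
Set $t_k=\tau(n_k)\wedge T$. Let $h_k=\E[h\mid\F_{-t_k}]$, and let $g_k$ be the conditional expectation of $g$ given the noise after time $t_k$. Define
\[
\lambda_k=\EE(h-h_k)(X),\qquad \Phi_k(n,x)=\frac1n\log\E\big[e^{n(h-h_k)(x)}\mid\F_{-t_k}\big].
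\]

\begin{lemma}\label{l.luck}
We have $\lambda_k\ge0$. Moreover, for $j<k$,
\begin{align}
\lambda_k&\ge cn_j^{-1}\log(t_k/t_j)-C\Gamma(t_j),\label{e.luck}\\
\EE\Phi_k(n_k,X)&\le\lambda_k+C\Gamma(t_k)+C/n_k.\label{e.Phi}
\end{align}
The bound \eqref{e.Phi} also holds for $k=0$.
\end{lemma}

\begin{proof}
Write $t=t_k$. By time reversal and the nonnegativity of relative entropy,
\begin{equation}\label{e.two}
2\lambda_k=\EE\int\mu\,(h+g-h_k-g_k)\ge\EE\log\int e^{h+g}-\EE\log\int e^{h_k+g_k}.
\end{equation}
The right side is nonnegative by Jensen's inequality. This also settles \eqref{e.luck} when $t_j=T$.

Otherwise $t_j=\tau(n_j)$. Take $t'$ from Lemma~\ref{l.peak} with $n=n_j$, and insert at time $0$ an independent slab of duration $t'$, with propagator $\tilde Z$. By Jensen's inequality,
\[
\EE\log Z_{s+s'+t'}(0,0)\ge\EE\log\iint e^{h_k(x)}\tilde Z(x,y)e^{g_k(y)}\,dx\,dy .
\]
Insert $1=\int p_t(x-u)\,du$. By \eqref{e.semi}, we can bound $h_k$ and $g_k$ below by their tangent parabolas at $u$. The double integral is then at least $c\int e^{h_k(u)+g_k(u)}\Xi(u)\,du$, where
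\[
\Xi(u)=t^{-d/2}\iint e^{v\cdot(x-u)+v'\cdot(y-u)-(|x-u|^2+|y-u|^2)/t}\,\tilde Z(x,y)\,dx\,dy .
\]
Here $v,v'$ depend on $u$ but not on $\tilde Z$. The mean of $\log\Xi(u)$ over $\tilde Z$ is a convex function of $(v,v')$. It is even by reflection symmetry, so it is at least $\mathcal I(t',t)$. Jensen's inequality in $u$, together with \eqref{e.ins} and \eqref{e.two}, gives
\[
2\lambda_k\ge\mathcal I(t',t)-\gamma t'-5D(t')-C .
\]
Lemma~\ref{l.peak} now yields \eqref{e.luck}.

For \eqref{e.Phi}, let $f=Z_{-s,-t}(0,\cdot)$. By Corollary~\ref{c.cg}(i) with $S=t$,
\[
\Phi_k(n_k,\cdot)\le(h-h_k)+(\log P_{2t}f-h)+\gamma t+C\Gamma(t)+C/n_k .
\]
By Jensen's inequality,
\[
\EE(\log P_{2t}f-h)(X)\le\EE\log\int e^gP_{2t}f-\EE\log\int e^{h+g}.
\]
Putting noise into the heat kernel $p_{2t}$ and using \eqref{e.J}, the first term on the right is at most $\EE\log Z_{s+s'+t}(0,0)-m(2t)$. By \eqref{e.ins}, the difference is at most $-\gamma t+CD(t)$.
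\end{proof}

\subsection{Proof of Proposition~\ref{p.growth}}
Let $K$ be the first index with $t_K=T$, so that $K\le C\log T$. We first show that, for some fixed integer $i$ and all large $T$,
\begin{equation}\label{e.total}
\sum_{k=0}^{K+i}n_k\lambda_k\ge c\log T .
\end{equation}
By \eqref{e.luck} and \eqref{e.sum},
\[
\sum_{j=0}^Kn_j\lambda_{j+i}\ge c\Big(i\log T-\sum_{j<i}\log t_j\Big)-C\log T,
\]
with constants independent of $i$. Fix $i$ with $ci\ge C+2$. If $\tau(n_i)<\infty$, the sum over $j<i$ is bounded and \eqref{e.total} follows. If $\tau(n_i)=\infty$, then $t_i=T$, and \eqref{e.total} follows from \eqref{e.luck} with $j=0$ and $k=i$.

Let $\theta\in(0,1/2)$, $h_{-1}=h$ and $\lambda_{-1}=0$. Define
\[
G=\sum_{k=0}^{K+i}\Big(\theta n_k(h_{k-1}-h_k)-\log\E\big[e^{\theta n_k(h_{k-1}-h_k)}\mid\F_{-t_k}\big]\Big).
\]
Successive conditioning shows that $\E e^{G(x)}=1$. By Jensen's inequality, the $k$th logarithm is at most $\theta n_k\Phi_k(\theta n_k,x)$. Since $\Phi_k(\cdot,x)$ is convex and vanishes at $0$, this is at most $\theta^2n_k\Phi_k(n_k,x)$. Summation by parts gives $\sum n_k(\lambda_k-\lambda_{k-1})\ge\frac78\sum n_k\lambda_k$. Hence, by \eqref{e.Phi} and \eqref{e.sum},
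\[
\EE G(X)\ge\big(\tfrac78\theta-\theta^2\big)\sum_{k=0}^{K+i}n_k\lambda_k-C\theta^2\log T .
\]
For small $\theta$ this is at least $c\log T$, by \eqref{e.total}. Lemma~\ref{l.NP} finishes the proof.\qed

\section{Polymers between two boxes}\label{s.box}

From now on $d$ is arbitrary and \eqref{e.G} is assumed.

\subsection{Choice of scale}
We look for a scale at which passing through prescribed cubes has a definite cost.

\begin{lemma}\label{l.scale}
There are constants $a_1,\theta,\kappa>0$ with the following property. For every large $T$, there exist $\ell\in[T^\theta,T^{1/2}]$, $0<n\le\ell^{-a_1}$ and $r>0$ such that
\[
c\le n\Gamma(\ell)\le C,\qquad c\le nr^2/\ell\le C,
\]
and every probability measure $\varpi$ on a product of two cubes of side $r$ satisfies
\begin{equation}\label{e.cost}
\E\Big(\int\bar Z_\ell\,d\varpi\Big)^n\le e^{n\gamma\ell-\kappa}.
\end{equation}
\end{lemma}

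\begin{proof}
By \eqref{e.G} and \eqref{e.grow}, $\Theta(t)\ge t^{a/2}$ for large $t$. Hence $\gamma<0$, and $cn^{-2}\le\tau(n)\le n^{-C}$ for small $n$. Apply \eqref{e.sum} with $t_k=\tau(n_k)$ and $K$ a small multiple of $\log T$. We find an index $k\in[K/2,K]$ such that $n'=n_k$ and $S=\tau(n')$ satisfy
\[
\Gamma(S)\le C/n',\qquad T^\theta\le S\le T^{1/3}.
\]

Let $t=e^LS$, and take $t'$ from Lemma~\ref{l.peak}. Splitting $[0,2t+t']$ into intervals of lengths $t,t',t$ and using \eqref{e.J},
\[
\gamma(2t+t')\ge m(2t+t')\ge2m(t)+\mathcal I(t',t)-C .
\]
Thus $\gamma t-m(t)\ge(cL-C)/n'$. By convexity, for $n\le1/\Gamma(t)$,
\[
F_t(n)\le m(t)+2n\Gamma(t)^2 .
\]
Apply Lemma~\ref{l.cell} with duration $\ell=t-2S+2$ and $r^2=S/n'$. It gives
\[
\mathcal M\le\gamma\ell-(cL-C)/n'+2n\Gamma(t)^2+CL .
\]
Fix $L$ so large that $cL-C\ge3$ and $\ell\ge S$. By \eqref{e.grow}, $\Gamma(t)\le C_L/n'$. Taking $n=\kappa n'$ with $\kappa$ small, we get $\mathcal M\le\gamma\ell-1/n'$ for large $T$. This is \eqref{e.cost}.
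\end{proof}

\subsection{Uniform estimates}
The following lemma is proved in Appendix~\ref{a.osc}.

\begin{lemma}\label{l.unif}
For every $A$ there is a $C$ with the following property. If $2\le s\le N$, then with probability at least $1-CN^{-A}$, for all $x,y$ and all $x',y'$ within distance $d$ of them,
\begin{align*}
|\log\bar Z_s(x,y)-\gamma s|&\le C\Gamma(s)\log(N+|x|+|y|),\\
|\log\bar Z_s(x',y')-\log\bar Z_s(x,y)|&\le C\sqrt{\log(N+|x|+|y|)}.
\end{align*}
\end{lemma}

Suppose that these bounds hold on a time interval of length $s$ and on the two parts into which an intermediate time cuts it. Then the density \eqref{e.gibbs} is at most the Brownian bridge density times $\exp(C\Gamma(s)\log(N+|x|+|y|+|z|))$. So, for all $x,y$, with polymer probability at least $1-1/N$, the position at the intermediate time is within
\begin{equation}\label{e.dev}
C\sqrt{s\,\Gamma(s)\log(N+|x|+|y|)}
\end{equation}
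of the linear interpolation between $x$ and $y$.

\subsection{Counting midpoints}
Let $\ell,n,r$ be as in Lemma~\ref{l.scale}. Let $t$ be the power of two with
\[
\ell\log^4\ell\le t<2\ell\log^4\ell .
\]

\begin{proposition}\label{p.count}
Fix $\eps\in(0,1)$. Let $\mathcal A$ be the set of $z$ with $|z|\le t^2$ such that $\rho_t(z\mid x,y)\ge t^{-\eps}$ for some $x,y\in[-r/2,r/2]^d$. For large $T$, the Lebesgue measure of $\mathcal A$ satisfies $\E|\mathcal A|\le2t^{10\eps}$.
\end{proposition}

\begin{proof}
Put $A=2d+2$. It suffices to find an event of probability at least $1-Ct^{1-A}$ on which $|\mathcal A|\le t^{10\eps}$. We describe this event on $[-t,0]$, and impose the time-reversed conditions on $[0,t]$ as well.

Let $j=\lceil\delta\log t\rceil$, with $\delta\in(0,1)$ to be chosen. Set
\[
J=\lfloor t/(2j\ell)\rfloor,\qquad s_q=-3t/4+qj\ell\quad(0\le q\le J).
\]
We call $[s_q,s_{q+1}]$ the $q$th \emph{run}. Put $\mathcal E_1=\Gamma(t)\log t$ and $W=C\sqrt{t\mathcal E_1}$, with $C$ large. Since $jJ$ is of order $\log^4t$, \eqref{e.grow} and Lemma~\ref{l.scale} give
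\begin{equation}\label{e.small}
\mathcal E_1=o(jJ/n),\qquad r\le W\le\min(t,r\log^Ct).
\end{equation}

\emph{Step 1: regularity.} With probability at least $1-Ct^{1-A}$, the following hold.
\begin{enumerate}
\item[(a)] The bounds of Lemma~\ref{l.unif}, with $N=2t$, hold on $[-t,t]$, $[-t,0]$, and all the intervals $[-t,s_q]$ and $[s_q,0]$.
\item[(b)] They hold on $[s,0]$ for all $s\in[-3t/4,-t/4]$ outside a set of measure at most $1$. We call such $s$ \emph{regular}.
\item[(c)] For $x,z\in\mathbb Z^d$ of norm at most $2t$, the polymer $\mu_{x,z}$ from $(-t,x)$ to $(0,z)$ leaves the ball of radius $t^2$ with probability at most $e^{-t}$.
\end{enumerate}
Here (b) follows from Fubini's theorem and Markov's inequality. For (c), the part of $\bar Z$ coming from such paths has mean at most $Ce^{-ct^3}$, while $\bar Z\ge e^{-Ct}$ by (a).

By (a), $\mathcal A$ lies in the ball of radius $W$. Also, within distance $CW$ of the origin, moving an argument by $O(1)$ changes the propagators in (a) by a factor $t^{o(1)}$. In particular, the polymer densities at times $0$ and $s_q$ are at most $t^{o(1)}$ there.

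\emph{Step 2: productive runs.} Put $\beta=j(\gamma\ell-\kappa/2n)$. For a path $X$ from $(-t,x)$ to $(0,z)$, call the $q$th run \emph{productive} if
\begin{equation}\label{e.prod}
\log\frac{Z_{-t,0}(x,z)}{Z_{-t,s_q}(x,X_{s_q})\,Z_{s_{q+1},0}(X_{s_{q+1}},z)}\ge\beta .
\end{equation}
Let $x,z$ be lattice points of norm at most $2W$. By \eqref{e.dev}, with $\mu_{x,z}$-probability $1-o(1)$ we have $|X_{s_q}|\le CW$ for all $q$. We claim that some run is then productive.

Write $\zeta_q=\log Z_{-t,s_q}(x,X_{s_q})$. The left side of \eqref{e.prod} equals $\zeta_{q+1}-\zeta_q$ minus the logarithm of the polymer density at $X_{s_{q+1}}$. So it is at least $\zeta_{q+1}-\zeta_q-\log t$. By (a), its sum over $q<J$ is at least
\[
\gamma jJ\ell-C\mathcal E_1-J\log t .
\]
By \eqref{e.small}, this exceeds $J\beta$, which proves the claim.

\emph{Step 3: itineraries.} Tile $\R^d$ by cubes of side $r$. An \emph{itinerary} is a tuple $\pi=(q,Q_0,\dots,Q_j)$ in which $Q_0$ meets the ball of radius $CW$. A path \emph{has itinerary $\pi$} if its $q$th run is productive and $X_{s_q+i\ell}\in Q_i$ for $0\le i\le j$.

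Let $Z^\pi$ be the partition function over the $q$th run of the paths that visit these cubes, with the starting point integrated against Lebesgue measure on $Q_0$. By \eqref{e.prod}, for all $x,z$,
\begin{equation}\label{e.it}
\mu_{x,z}[X\text{ has itinerary }\pi]\le e^{-\beta}Z^\pi .
\end{equation}
Let $\mathrm{En}(\pi)$ be the sum of the squared distances between the centers of consecutive cubes, divided by $r^2$. Apply \eqref{e.cost} conditionally at each of the $j$ steps. Since $r^{dn}\le C$ and $nr^2\ge c\ell$,
\begin{equation}\label{e.mom}
\E(e^{-\beta}Z^\pi)^n\le Ce^{-\kappa j/2}\min\big(1,e^{Cj-c\,\mathrm{En}(\pi)}\big).
\end{equation}

There are at most $\log^Ct$ choices of $(q,Q_0)$. Hence there is a constant $C_2$, independent of $\delta$, such that with probability at least $1-t^{-A}$,
\[
\sum_{\mathrm{En}(\pi)>C_2\log t}e^{-\beta}Z^\pi\le\tfrac14 .
\]
Call the remaining itineraries \emph{admissible}. Counting lattice points in a ball of $\R^{dj}$, their number is at most $(CC_2/\delta)^{dj/2}\log^Ct$. Fix $\delta$ so that this is at most $t^\eps/2$. By Step 2 and \eqref{e.it}, for each pair $x,z$ as in Step 2, some admissible itinerary has $\mu_{x,z}$-probability at least $t^{-\eps}$.

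\emph{Step 4: many paths with one itinerary.} Let $Z^{\pi,M}$ be the partition function of $M$ paths, each restricted as in $Z^\pi$, with the additional weight
\[
\exp\Big(-\sum_{i<l}\int_{s_q}^{s_{q+1}}R(X^i_s-X^l_s)\,ds\Big).
\]
The total weight is exactly $e^{G-\frac12\Var G}$ for $G=\sum_i\int\eta(s,X^i_s)ds$. Since $R\ge0$, the covariance of $G$ decreases pointwise if each path is given its own independent noise. Kahane's inequality and \eqref{e.mom} thus give
\[
\E(e^{-M\beta}Z^{\pi,M})^n\le\big(\E(e^{-\beta}Z^\pi)^n\big)^M\le C^Mt^{-M\kappa\delta/2}.
\]
Fix a large constant $M$. By Markov's inequality, with probability at least $1-t^{-A}$,
\begin{equation}\label{e.BK}
e^{-M\beta}Z^{\pi,M}\le e^{-1/n}\qquad\text{for every admissible }\pi .
\end{equation}
We now work on the intersection of all the events above and suppose that $|\mathcal A|>t^{10\eps}$.

\emph{Step 5: Ramsey's theorem.} Round all points to the lattice. By Step 1, we get more than $t^{10\eps}$ distinct lattice points $z_i$, with lattice endpoints $x_i,y_i$, such that $\rho_i=\rho_t(\cdot\mid x_i,y_i)$ satisfies
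\[
\rho_i(z_i)\ge t^{-2\eps},\qquad \sum_l\rho_i(z_l)\le t^\eps .
\]
Assign to each $i$ an admissible itinerary of probability at least $t^{-\eps}$ on each side of time $0$. At least $t^{8\eps}$ indices receive the same pair of itineraries.

For each $i$, at most $t^{7\eps}$ indices $l$ have $\rho_i(z_l)>t^{-6\eps}$. So among the indices with the same pair of itineraries we can select $4^M$ for which $\rho_i(z_l)\le t^{-6\eps}$ whenever $i\ne l$. Define
\[
\chi^-_{il}=\frac{Z_{-t,0}(x_i,z_l)Z_{-t,0}(x_l,z_i)}{Z_{-t,0}(x_i,z_i)Z_{-t,0}(x_l,z_l)},\qquad
\chi^+_{il}=\frac{Z_{0,t}(z_l,y_i)Z_{0,t}(z_i,y_l)}{Z_{0,t}(z_i,y_i)Z_{0,t}(z_l,y_l)}.
\]
For distinct selected indices,
\[
\chi^-_{il}\chi^+_{il}=\frac{\rho_i(z_l)\rho_l(z_i)}{\rho_i(z_i)\rho_l(z_l)}\le t^{-8\eps}.
\]
One of the two factors is therefore at most $t^{-4\eps}$. By Ramsey's theorem, there are $M$ indices for which it is the same factor for every pair. By symmetry we may assume that $\chi^-_{il}\le t^{-4\eps}$ for $1\le i<l\le M$. Let $\pi$ be the common itinerary on $[-t,0]$.

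\emph{Step 6: the selected polymers avoid each other.} Sample $X^i$ from $\mu_{x_i,z_i}$, independently for $i\le M$. By the Chapman--Kolmogorov identity,
\[
\frac{Z_{s,0}(X^i_s,z_l)\,Z_{s,0}(X^l_s,z_i)}{Z_{s,0}(X^i_s,z_i)\,Z_{s,0}(X^l_s,z_l)},\qquad -t\le s<0,
\]
is a continuous positive martingale starting from $\chi^-_{il}$.

Suppose that $s$ is regular, $|X^i_s-X^l_s|\le1$, and both points lie in the ball of radius $t^2$. The heat kernels contribute to the ratio a factor $\exp((X^i_s-X^l_s)\cdot(z_l-z_i)/|s|)\ge c$. By (b), the ratio is then at least $t^{-\eps}$. Doob's inequality and (c) show that $X^i$ and $X^l$ come within distance $1$ at a regular time with probability at most $2t^{-3\eps}$.

Each $X^i$ has itinerary $\pi$ with probability at least $t^{-\eps}$. Conditionally on all of them having it, a given pair therefore has such an encounter with probability at most $2t^{-\eps}$. So with probability at least $\frac12t^{-M\eps}$, all $M$ paths have itinerary $\pi$ and there is no encounter.

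On this event the additional weight of Step 4 is at least $e^{-M^2R(0)}$, since $R$ is supported in the unit ball. Arguing as for \eqref{e.it} and using \eqref{e.BK},
\[
\tfrac12t^{-M\eps}\le e^{M^2R(0)}e^{-M\beta}Z^{\pi,M}\le e^{M^2R(0)-1/n}.
\]
As $1/n\ge\ell^{a_1}$, this is false for large $T$. Hence $|\mathcal A|\le t^{10\eps}$.
\end{proof}

\section{Proofs of the main theorems}\label{s.proof}

Property \eqref{e.G} holds for $d=2$ by Proposition~\ref{p.growth}. It holds under the hypothesis of Theorem~\ref{t.high} by \eqref{e.tail}. The following two proofs use nothing else, so they also prove Theorem~\ref{t.high}.

\begin{proof}[Proof of Theorem~\ref{t.mid}]
Take $t$ and $r$ as in Proposition~\ref{p.count}, so that $t\ge T^\theta$ and $t^{1+a_1/2}\le r^2\le t^2$. Let $\mathcal A_*$ be the stationary random set of points $z$ such that $\rho_t(z\mid x,y)\ge t^{-\eps}$ for some $x,y$ within distance $t^{1+\eps}$ of $z$.

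Classify these $(x,y)$ by the pair of cubes of side $r$ that contains them. There are at most $Cr^{-d}(t^{1+\eps}/r)^d$ relevant pairs per unit volume. A shear and a translation move the centers of any such pair to the origin. So each pair contributes a set of expected measure at most $\E|\mathcal A|$. Averaging over a large ball, we get for small $\eps$
\begin{equation}\label{e.small-scale}
\PP[0\in\mathcal A_*]\le C(t^{1+\eps}/r^2)^d\,t^{10\eps}\le t^{-\eps}.
\end{equation}

To pass from $t$ to $T$, we use a straightness argument as in \cite{New,BL}. List the powers of two from $t$ up to $T/2$, followed by $T$. For consecutive times $s<s'$ in this list, impose Lemma~\ref{l.unif} with $N=T$ on $[0,s]$, $[s,s']$ and $[0,s']$. Do the same for negative times. These conditions hold with probability at least $1-1/T$.

Consider the polymer from $(0,0)$ to $(T,y)$, with $|y|\le T^{1+\eps\theta/2}$. We apply \eqref{e.dev} from the top of the list downward, recalling that $\Gamma(s)\le Cs^{2/3}$ and $s\ge T^\theta$. With polymer probability at least $1/2$, we have $|X_s/s-X_{s'}/s'|\le1$ at every step, and hence $|X_t|\le t^{1+\eps}$. The same holds at negative times for $|x|\le T^{1+\eps\theta/2}$. Restricting the numerator of $\rho_T$ to these two events and using the Chapman--Kolmogorov identity,
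\[
\tfrac14\rho_T(0\mid x,y)\le\sup_{|x'|,|y'|\le t^{1+\eps}}\rho_t(0\mid x',y').
\]
Together with \eqref{e.small-scale}, this proves the theorem with $c=\eps\theta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $c$ be as in Theorem~\ref{t.mid}. Let $\mathcal B_k$ be the set of $z$ such that $\rho_{2^k}(z\mid x,y)>2^{-ck}$ for some $x,y$ within distance $2^{k(1+c)}$ of $z$. By the Borel--Cantelli lemma and Fubini's theorem, the following hold almost surely.
\begin{itemize}
\item Lebesgue-almost every $z$ belongs to only finitely many of the sets $\mathcal B_k$.
\item For all large $k$, the bounds of Lemma~\ref{l.unif} with $N=2^{k+1}$ hold on $[0,2^k]$, $[2^k,2^{k+1}]$, $[0,2^{k+1}]$ and their mirror images.
\end{itemize}
Fix such a realization of the noise, and suppose that $\Pi$ is a bi-infinite polymer.

Put $v_k=1+2^{-k}|X_{2^k}|$. By \eqref{e.dev} and the Borel--Cantelli lemma, $\Pi$-almost surely, for all large $k$,
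\[
v_{k+1}\le v_k+2^{-k}|X_0|+C2^{-k/6}\sqrt{k+\log(|X_0|+v_{k+1})}\le v_k+2^{-k/7}v_{k+1}.
\]
So $(v_k)$ is bounded, and the same holds at negative times. For a ball $B$ and large $k$,
\[
\Pi[X_0\in B]\le\Pi\big[\max_\pm|X_{\pm2^k}|>2^{k(1+c/2)}\big]+2^{-ck}|B|+\Pi[X_0\in\mathcal B_k].
\]
The first two terms tend to $0$. So does the third, because $X_0$ has a density under $\Pi$. Thus $\Pi[X_0\in B]=0$ for every ball $B$, a contradiction.

Finally, let $U,V$ be as in the statement, with $I=\int U(0,x)V(0,x)dx<\infty$. The densities
\[
I^{-1}U(s,x_s)\prod_{u=s}^{t-1}Z_{u,u+1}(x_u,x_{u+1})\,V(t,x_t)
\]
are consistent, so they define a bi-infinite polymer. This is impossible.
\end{proof}

\section{Further discussions}\label{s.disc}

\subsection{Higher dimensions}
The assumption $d=2$ enters only through Proposition~\ref{p.growth}. In dimension $d$, the proof of Lemma~\ref{l.NP} loses a factor $T^{d/2-1}$, which the small power gained in Section~\ref{s.growth} does not compensate. We therefore do not obtain an unconditional result for $d\ge3$. The hypothesis of Theorem~\ref{t.high} fails in weak disorder, where a different argument is needed.

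\subsection{Exponents}
Our constants are not explicit, and we neither identify the fluctuation exponents nor prove that they exist. If the transversal scale is $t^{\zeta}$, the count in Section~\ref{s.proof} suggests that points carrying a non-negligible midpoint density for some endpoints at distance $O(t)$ occupy a fraction $t^{-d(2\zeta-1)+o(1)}$ of space. The prediction in \cite[Section 5.3]{DGK} for the critical size of a higher-dimensional torus is not addressed here.

\appendix

\section{Very strong disorder in dimension two}\label{a.vsd}

We show that $\gamma<0$ when $d=2$, adapting Lacoin's argument \cite{Lac}. Let $\nu$ be a probability measure on the centered square of side $\sqrt t$, and let $\mathsf Z=\iint\nu(dx)Z_t(x,y)dy$. It suffices to show that $\E\mathsf Z^{1/2}\to0$ uniformly in $\nu$.

Indeed, tile the plane by squares of side $\sqrt t$. The part of $\mathsf Z$ that ends in the square indexed by $i\in\mathbb Z^2$ has half moment at most $\min(o(1),Ce^{-c|i|^2})$. These bounds sum to less than $1$ for large $t$. The decomposition in the proof of Corollary~\ref{c.cg} then gives $\gamma\le\gamma(1/2)<0$.

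Fix $K$. For $0\le s$ and $s+1\le s'\le t$, let
\[
k(s,x,s',x')=(s'-s)^{-1}\,\mathbf 1\{|x|\le K\sqrt t,\ |x'-x|\le K\sqrt{s'-s}\},
\]
and let $k=0$ otherwise. The double Wiener integral $Y=\iint k\,d\xi\,d\xi$ has $\E Y^2\le C_Kt^2\log t$. Put
\[
I=\Big(\int\phi\Big)^2\iint_{0\le s\le s'-1\le t-1}\frac{ds\,ds'}{s'-s},
\]
which is of order $t\log t$.

Under the measure $\mathsf Z\,d\PP$, the noise is shifted by $\phi(x-B_s)$, where $B$ is an independent Brownian motion started from $\nu$. Then $Y$ becomes $Y+Y_1+Y_2$, with $Y_1$ linear in the noise and $Y_2$ a function of $B$.

The kernel of $Y_1$ is at most $C\log t$ and has integral at most $C_Kt^2$. So $\E Y_1^2\le C_Kt^2\log t$. Also $0\le Y_2\le I$, and the mean of $Y_2$ is at least $(1-\eps_K)I$, where $\eps_K\to0$ as $K\to\infty$. For the event $E=\{Y\ge I/4\}$ we get
\[
\PP[E]\le C_K/\log t,\qquad \E[\mathsf Z;E^c]\le2\eps_K+C_K/\log t .
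\]
Since $\E\mathsf Z^{1/2}\le\PP[E]^{1/2}+\E[\mathsf Z;E^c]^{1/2}$, it remains to let $t\to\infty$ and then $K\to\infty$.

\section{Proof of Lemma~\ref{l.unif}}\label{a.osc}

We first show that, uniformly in $s\ge2$, $|y|\le1$ and $p\ge2$,
\begin{equation}\label{e.incr}
\|\log\bar Z_s(0,y)-\log\bar Z_s(0,0)\|_p\le C\sqrt p .
\end{equation}
Let $h=\log Z_s(0,\cdot)$ and $u_i=2^i\wedge s$, and put $h_i=\E[h\mid\F_{s-u_i}]$. Gaussian concentration gives $\|h(y)-h_i(y)\|_p\le C\sqrt{pu_i}$. For a unit vector $e$, \eqref{e.semi} shows that
\[
q_i(w)=\frac{h_i(we)-h_i(0)}w+\frac w{2u_i}
\]
is nondecreasing in $w>0$. With $w_i=u_i^{3/4}$,
\[
q_i(w_i)\le q_i(w_{i+1}),\qquad \|q_i(w_{i+1})-q_{i+1}(w_{i+1})\|_p\le C\sqrt p\,u_i^{-1/4}.
\]
When $u_i=s$, we have $h_i=m(s)+\log p_s$, and so $q_i\equiv0$. Summing over $i$ gives $\|q_0(1)_+\|_p\le C\sqrt p$. This bounds the positive part of the increment in \eqref{e.incr}. The negative part follows by stationarity, and increments in the first variable follow by time reversal.

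Next, each first derivative of $\log\bar Z_s$ is the polymer average of a stochastic integral $Y=\int_0^sb(u)\,\partial\eta(u,B_u)du$ with $|b|\le1$. Its absolute value is at most the logarithm of the polymer average of $e^{|Y|}$. By the Cauchy--Schwarz inequality and $\E\bar Z_s^{-2}\le e^{Cs}$, that average has mean at most $e^{Cs}$. Hence $\|\nabla\log\bar Z_s\|_p\le C_ps$.

Fix a unit cube of $\R^{2d}$. By Morrey's inequality, with probability at least $1-C_AN^{-A}$, the function $\log\bar Z_s$ is $\frac12$-H\"older on this cube with constant $N^2$. Apply \eqref{e.incr} and a union bound on a grid of mesh $N^{-4}$, and apply \eqref{e.tail} at one corner. With probability at least $1-C_AN^{-A}$, the oscillation on the cube is at most $C_A\sqrt{\log N}$, and the distance from $\gamma s$ is at most $C_A\Gamma(s)\log N$.

Finally, use this for every unit cube, with $N$ replaced by $N$ plus the distance of the cube from the origin, and with $A$ replaced by $A+2d+1$. Summing the failure probabilities proves the lemma.\qed

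\end{document}
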